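\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}

\begin{document}

\title[Fully nonlinear equations in two variables]{Fully nonlinear equations in two variables without uniform ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $F(D^2u)=0$ in the plane when $F$ is only continuous and strictly increasing. We prove that $C^{1,1}$ solutions are $C^2$, and that the Dirichlet problem in a uniformly convex domain with $C^{1,1}$ data has a classical solution. Singularities of arbitrary viscosity solutions propagate to the boundary along segments. For equations in the eigenvalues of $D^2u$ we give a necessary and sufficient condition for interior regularity.
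\end{abstract}
\maketitle

\section{Introduction}

The regularity problem for a fully nonlinear elliptic equation
\begin{equation}\label{eq}
F(D^2u)=0 \quad \text{in } \Omega\subset\R^n
\end{equation}
asks whether its solutions have continuous second derivatives. The comparison principle and Perron's method produce a continuous viscosity solution under very general conditions \cite{CIL}. The hard step is to show that this solution is classical.

For uniformly elliptic $F$ much is known. Nirenberg \cite{N} obtained $C^{2,\alpha}$ estimates in two dimensions in 1953. Evans \cite{E} and Krylov \cite{Kr} did so in every dimension for concave $F$, and without concavity there are singular solutions for $n\ge5$ \cite{NTV}. Without uniform ellipticity, the classical results depend on the form of the equation. In the plane there are the interior estimates of Alexandrov \cite{A} and Heinz \cite{H} for the Monge--Amp\`ere equation, and of Warren and Yuan \cite{WY} for the special Lagrangian equation. Caffarelli, Nirenberg and Spruck \cite{CNS} solved the Dirichlet problem for a class of concave functions of the eigenvalues.

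Here we take $n=2$ and assume only that $F$ is continuous on the symmetric matrices, vanishes somewhere, and is \emph{strictly elliptic}:
$$F(A+N)>F(A)\quad\text{whenever } N\ge0,\ N\neq0 .$$
The equation $u_{11}=0$ shows that strictness cannot be dropped. The question we address is: \emph{Does Nirenberg's $C^2$ theory survive for every strictly elliptic $F$?}

The set $K=\{F=0\}$ has the property
\begin{equation}\label{det}
\det(A-B)<0\quad\text{for all distinct } A,B\in K,
\end{equation}
so $\nabla u$ solves an elliptic differential inclusion. Such inclusions are equivalent to equations $\mathrm{div}\,\mathbf a(\nabla v)=0$ with $\mathbf a$ strictly monotone. The study of their regularity under purely qualitative assumptions began with De Silva and Savin \cite{DS}, in the variational case. Lacombe and Lamy \cite{LL} proved $C^1$ regularity when ellipticity degenerates at finitely many points, and gave an example which is not $C^1$. Lamy and Tione \cite{LT}, building also on \cite{La}, treated certain curves of degeneracy. In general they showed that the gradient is continuous outside an $\mathcal H^1$-null set. They ask (Question (Q:DI) in \cite{LT}) whether Lipschitz solutions of an elliptic inclusion are $C^1$, or at least $C^1$ outside a closed null set. For \eqref{eq} these results leave open whether a $C^{1,1}$ solution is $C^2$ in any open set, and they say nothing about solutions with unbounded Hessian.

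Our first theorem solves the Dirichlet problem.

\begin{thm}\label{T1}
Let $F$ be strictly elliptic, let $\Omega\subset\R^2$ be a bounded uniformly convex $C^2$ domain, and let $\varphi\in C^{1,1}(\overline\Omega)$. Then \eqref{eq} has a unique solution $u\in C^2(\Omega)\cap C(\overline\Omega)$ with $u=\varphi$ on $\p\Omega$.
\end{thm}

If $F$ is smooth with positive definite derivative, it follows from the linear theory that $u\in C^\infty(\Omega)$. The second theorem answers the question of Lamy and Tione for the inclusions that come from \eqref{eq}. In contrast with the example of \cite{LL}, there are no singular points at all.

\begin{thm}\label{T2}
Let $F$ be strictly elliptic, and let $u$ solve \eqref{eq} in $B_1\subset\R^2$ with $|D^2u|\le M$. Then $u\in C^2(B_1)$, and in $B_{1/2}$ the Hessian has a modulus of continuity depending only on $F$ and $M$. In particular, entire solutions with bounded Hessian are quadratic polynomials.
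\end{thm}

Solutions that are merely continuous may be singular, but only in one way.

\begin{thm}\label{T3}
Let $F$ be strictly elliptic, and let $u\in C(\overline B_1)$ be a viscosity solution of \eqref{eq} in $B_1\subset\R^2$. Suppose that $u$ is not $C^2$ in any neighborhood of $x_0\in B_1$. Then there are a unit vector $e$ and $m\in\R$ such that
\begin{enumerate}
\item $u(x_0+te)-mt^2/2$ is affine in $t$, from $t=0$ until $x_0+te$ reaches $\p B_1$;
\item either $Ae\cdot e>m$ for all $A\in K$, or $Ae\cdot e<m$ for all $A\in K$.
\end{enumerate}
In particular, if $Ae\cdot e$ is unbounded above and below on $K$ for every $e$, then all viscosity solutions are $C^2$.
\end{thm}

For example, every viscosity solution of $u_{11}^3+u_{22}=0$ is $C^2$.

Finally, let $F$ depend only on the eigenvalues $\lambda_1\ge\lambda_2$. If $\lambda_1$ is unbounded above and $\lambda_2$ is unbounded below on $K$, then all solutions are $C^2$ by Theorem \ref{T3}. Otherwise, after changing the sign of $u$ if necessary and adding a multiple of $|x|^2$, the equation becomes
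\begin{equation}\label{hess}
\lambda_2=f(\lambda_1),\qquad \lambda_1\ge t_0,
\end{equation}
where $f$ is continuous, $f(t_0)=t_0>0$, and $f$ decreases strictly to $0$.

\begin{thm}\label{T4}
All viscosity solutions of \eqref{hess} in planar domains are $C^2$ if and only if
\begin{equation}\label{osg}
\int_{t_0}^\infty\sqrt{\frac{f(t)}{t}}\,dt=\infty .
\end{equation}
\end{thm}

The Monge--Amp\`ere equation and the special Lagrangian equation with nonzero phase have $f(t)\sim C/t$, and satisfy \eqref{osg}. For $f(t)\sim t^{-1}(\log t)^{-\gamma}$, regularity holds exactly when $\gamma\le2$.

Our method is that of De Silva and Savin \cite{DS}, applied one derivative higher. They localize the gradient by combining a Caccioppoli inequality for the Hessian determinant with the fact that a tangent plane cuts a solution into at least four pieces. We localize the Hessian, using the determinant of $D^2\p_1u$ and the six pieces cut out by an osculating paraboloid. The gradient bound in Theorem \ref{T3} adapts their barrier argument for thin components \cite[Proposition 6.2]{DS}.

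We borrow three further ideas. The compactness in Lemma \ref{comp} is \v Sver\'ak's \cite{Sv}. A flatness lemma with no quantitative ellipticity was proved in \cite{LT}, following \cite{FS}. It was also observed in \cite{LT} that the Monge--Amp\`ere measure of a blow-up concentrates at the origin. The new steps in Theorem \ref{T2} are that such blow-ups are homogeneous for every $F$, and that homogeneous solutions are excluded by a nonsmooth form of the Tait--Kneser theorem on osculating curves (see \cite{GTT}).

Section 2 introduces smooth approximations and their nodal properties. Section 3 contains the proofs of Theorems \ref{T1} and \ref{T2}. Theorems \ref{T3} and \ref{T4} are proved in Sections 4 and 5.

\section{The approximation}

We write $|A|$ for the operator norm. For a symmetric matrix $A$, let $G(A)$ be the unique number $t$ with $F(A-tI)=0$. Then $G$ has the same sign as $F$, so it defines the same viscosity sub- and supersolutions. It is strictly elliptic and satisfies $G(A+tI)=G(A)+t$, hence it is Lipschitz. After subtracting a quadratic polynomial from $u$, we assume that $G(0)=0$.

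Let $\widetilde G_k$ be the convolution of $G$ with a Gaussian of variance $1/k$, and set
$$G_k(A)=\Big(1-\frac1k\Big)\big(\widetilde G_k(A)-\widetilde G_k(0)\big)+\frac{\mathrm{tr}A}{2k},\qquad K_k=\{G_k=0\}.$$
The operators $G_k$ are real analytic and uniformly elliptic, and converge to $G$ locally uniformly. They satisfy $G_k(0)=0$ and $G_k(A+tI)=G_k(A)+t$, and \eqref{det} holds in each $K_k$. All of these properties are preserved by orthogonal changes of coordinates and by the change $u\mapsto-u$.

\begin{prop}\label{approx}
Let $\Omega$ be as in Theorem \ref{T1} and $\varphi\in C(\p\Omega)$. The equations $G(D^2u)=0$ and $G_k(D^2u_k)=0$ have unique viscosity solutions in $C(\overline\Omega)$ equal to $\varphi$ on $\p\Omega$. The $u_k$ are real analytic in $\Omega$, and $u_k\to u$ uniformly. If $\varphi\in C^{1,1}(\overline\Omega)$, the $u_k$ are uniformly Lipschitz.
\end{prop}

\begin{proof}
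The identity $G(A+tI)=G(A)+t$ gives the comparison principle, and the same holds for $G_k$. Affine functions solve all the equations. Since $\Omega$ is strictly convex, they provide barriers at the boundary that are independent of $k$. Existence follows from Perron's method and convergence from the method of relaxed limits \cite{CIL}.

By Nirenberg's theorem \cite{N} (see \cite[Section 17.3]{GT}), $u_k\in C^{2,\alpha}_{loc}$, and so $u_k$ is analytic. If $\varphi\in C^{1,1}$, the boundary data satisfy the bounded slope condition. Comparison with affine functions and with translates of $u_k$ then bounds $|\nabla u_k|$.
\end{proof}

The next statement is classical \cite{HW}; compare \cite[Theorem 5.3]{DS}.

\begin{thm}\label{nodal}
Let $v$ solve $G_k(D^2v)=0$ in a domain $\Omega$, and let $P$ be a polynomial of degree at most two with $D^2P\in K_k$. Assume that $w=v-P\not\equiv0$ vanishes at $x_0$ to order $d\ge2$. Let $D\subset\Omega$ be a bounded open set containing $x_0$.
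\begin{enumerate}
\item[(a)] If $D$ is convex and $w\in C(\overline D)$, then $w$ has at least $2d$ zeros on $\p D$.
\item[(b)] If $D\Subset\Omega$ is a disc, then $\{w=0\}$ contains $2d$ arcs from $x_0$ to $\p D$ which meet only at $x_0$.
\item[(c)] If $D\Subset\Omega$ and $\nabla w\ne0$ on $\p D$, then $\deg(\nabla w,D,0)\le1-d$.
\end{enumerate}
\end{thm}

\begin{proof}
The analytic function $w$ solves a linear elliptic equation $a_{ij}w_{ij}=0$. After a linear change of variables, its leading term at $x_0$ is a harmonic polynomial of degree $d$. Thus $w$ has $2d$ sectors of alternating sign at $x_0$, and $x_0$ is an isolated critical point of index $1-d$. In the same way every critical point is isolated and has negative index. This gives (c).

The zero set is a locally finite graph without endpoints. By the maximum principle it contains no cycle inside the disc $D$, which gives (b).

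For (a), the sectors lie in different components of $\{w\ne0\}\cap D$. Otherwise a closed curve on which $w$ has one sign, except at $x_0$, would surround a sector of the opposite sign. By the maximum principle, each of these components reaches a point of $\p D$ where $w\ne0$. Join $x_0$ to these points by arcs inside the components. The arcs meet only at $x_0$, so they arrive in the same cyclic order, and $w$ changes sign $2d$ times on $\p D$.
\end{proof}

We use this theorem when $P$ is the Taylor polynomial of $v$ at $x_0$, either of order one (then $d\ge2$) or of order two (then $d\ge3$).

\section{The proof of Theorems \ref{T1} and \ref{T2}}

\subsection{Statement of the localization Lemmas}

If $u_k$ solves $G_k(D^2u_k)=0$, then $\p_1u_k$ solves the linearized equation, and so
$$\mu_k:=-\det D^2(\p_1u_k)\,dx$$
is a nonnegative measure.

We call $(u,\mu)$ a \emph{limit solution} in a domain $\Omega$ if the following holds for a sequence of $k\to\infty$. There are solutions $u_k$ of $G_k(D^2u_k)=0$ in domains exhausting $\Omega$, with $|D^2u_k|\le M$ for a fixed $M$, such that $u_k\to u$ locally uniformly and $\mu_k\to\mu$ weakly. By interpolation, $\nabla u_k\to\nabla u$ locally uniformly.

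A \emph{blow-up} of $u$ at $x_0$ is a locally uniform limit $U$ of
$$r^{-2}\big(u(x_0+rx)-u(x_0)-r\nabla u(x_0)\cdot x\big)$$
along a sequence $r\to0$. The mass of $\mu_k$ is invariant under this scaling. Hence, by a diagonal argument,
\begin{equation}\label{blow}
\big(U,\ \mu(\{x_0\})\,\delta_0\big)\ \text{ is a limit solution in }\R^2 .
\end{equation}

The main step is the following.

\begin{prop}\label{main}
If $(u,\mu)$ is a limit solution in $\Omega$, then $u\in C^2(\Omega)$ and $u_k\to u$ in $C^2_{loc}(\Omega)$.
\end{prop}

It rests on four Lemmas. The first localizes the Hessian near a flat point, and the other three show that every point is flat.

\begin{lem}\label{flat}
Let $(u,\mu)$ be a limit solution. Assume that some blow-up at $x_0$ is a quadratic polynomial, with Hessian $A_0$. Then for each $\eps>0$ there is $r>0$ such that $|D^2u_k-A_0|\le\eps$ in $B_r(x_0)$ for all large $k$.
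\end{lem}

\begin{lem}\label{zero}
If $(U,0)$ is a limit solution in $\R^2$, then $U$ is a quadratic polynomial.
\end{lem}

\begin{lem}\label{point}
Let $(U,\kappa\delta_0)$ be a limit solution in $\R^2$ with $\kappa\ge0$, $U(0)=0$ and $\nabla U(0)=0$. Then $U$ is $C^2$ outside the origin and homogeneous of degree two.
\end{lem}

\begin{lem}\label{cone}
Let $U\in C^2(\R^2\setminus\{0\})$ be homogeneous of degree two, with $D^2U\in K$. Then $U$ is a quadratic polynomial.
\end{lem}

\subsection{A Caccioppoli-type identity}

For $v\in C^{1,1}_{loc}$ and $\xi\in C_0^\infty$, two integrations by parts give
\begin{equation}\label{cacc}
-\int\xi\det D^2v=Q_\xi(\nabla v),\qquad
Q_\xi(X):=\frac12\int\xi_{22}X_1^2-2\xi_{12}X_1X_2+\xi_{11}X_2^2 .
\end{equation}
As in \cite[Proposition 3.3]{DS}, no ellipticity constant appears. Taking $v=\p_1u_k$, we see that a bound on $D^2u_k$ gives a local bound on $\mu_k$. Thus every sequence $u_k$ with bounded Hessians has, after subtracting affine functions, a subsequence that defines a limit solution.

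\begin{lem}\label{comp}
Assume that $|D^2v_j|\le M$, $\|G(D^2v_j)\|_{L^\infty}\to0$, and $v_j\to v$ locally uniformly. Then $D^2v_j\to D^2v$ in $L^2_{loc}$, and $D^2v\in K$ a.e.
\end{lem}

\begin{proof}
Fix $\eps>0$. By \eqref{det} and compactness there is $c>0$ such that, as $i,j\to\infty$,
$$-\det(D^2v_i-D^2v_j)\ge c\,\chi_{\{|D^2v_i-D^2v_j|\ge\eps\}}-o(1).$$
Multiply by $\xi\ge0$ and integrate. By \eqref{cacc} the left side becomes $Q_\xi(\nabla v_i-\nabla v_j)$, which tends to $0$. Hence $D^2v_j$ is locally Cauchy in measure.
\end{proof}

In particular, a limit solution satisfies $D^2u\in K$ a.e., and
\begin{equation}\label{mu}
\int\xi\,d\mu=Q_\xi(\nabla\p_1u).
\end{equation}

We shall also use the following remark twice. By \eqref{det}, for each $e\neq0$ the map $A\mapsto Ae$ is injective on $K$. Suppose that $D^2U\in K$ depends only on $x_2$ in a disc. Then
$$\p_2U_{11}=\p_1U_{12}=0,\qquad \p_2U_{12}=\p_1U_{22}=0$$
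in the sense of distributions. So $D^2U\,e_1$ is constant, and therefore
\begin{equation}\label{oneD}
D^2U\ \text{ is constant in the disc.}
\end{equation}

\subsection{The proof of the localization Lemmas}

\begin{proof}[Proof of Lemma \ref{flat}]
We have $A_0\in K$. By \eqref{det} and compactness there is $c>0$ with the following property. For large $k$, every $A\in K_k$ with $|A|\le M$ and $|A-A_0|>\eps$ satisfies
$$\det(A_0-A)<0,\qquad |(A_0-A)x|\ge c|x|\quad\text{for all }x.$$
By hypothesis we can choose $r$ such that, for all large $k$,
$$|\nabla u_k(x)-\nabla u(x_0)-A_0(x-x_0)|\le cr/3\quad\text{in }\overline B_{2r}(x_0).$$
Suppose that $y\in B_r(x_0)$ and that $A=D^2u_k(y)$ satisfies $|A-A_0|>\eps$. Let $w$ be the difference between $u_k$ and its second order Taylor polynomial at $y$. Then
$$|\nabla w(x)-(A_0-A)(x-y)|\le 2cr/3\quad\text{on }\p B_r(y).$$
Hence $\nabla w$ has degree $-1$ in $B_r(y)$. This contradicts Theorem \ref{nodal}(c) with $d\ge3$.
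\end{proof}

\begin{proof}[Proof of Lemma \ref{zero}]
Fix $s>0$ and let $W(x)=U(x+se_1)-U(x)$. By \eqref{det}, $\det D^2W\le0$ a.e., with equality only where $D^2W=0$.

Set $X_R(y)=(\nabla\p_1U)(Ry)$. By Lemma \ref{comp}, applied to the rescalings of $U$, the family $\{X_R\}$ is precompact in $L^2_{loc}$. Therefore, as $R\to\infty$,
$$(\nabla W)(Ry)-sX_R(y)=\int_0^s\big(X_R(y+te_1/R)-X_R(y)\big)\,dt\to0\quad\text{in }L^2_{loc}.$$
Let $\xi\ge0$ equal $1$ in $B_1$. From \eqref{cacc} and \eqref{mu} we obtain
$$\int\xi(x/R)\,|\det D^2W|\,dx=s^2Q_\xi(X_R)+o(1)=s^2\int\xi(x/R)\,d\mu+o(1)=o(1).$$
Thus $D^2W=0$. Since $s$ is arbitrary, $D^2U$ depends only on $x_2$, and we conclude by \eqref{oneD}.
\end{proof}

For Lemma \ref{point} we need the following theorem of Pogorelov \cite[Chapter IX]{P} and Korobkov \cite{Ko}.

\begin{thm}\label{dev}
Let $v\in C^1(D)$, where $D\subset\R^2$ is a domain, and assume that $\nabla v(D)$ has measure zero. If $\nabla v$ is not constant in any neighborhood of $x\in D$, then there is a line $L$ through $x$ such that $\nabla v$ is constant on the component of $L\cap D$ that contains $x$.
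\end{thm}

\begin{proof}[Proof of Lemma \ref{point}]
By \eqref{blow} and Lemma \ref{zero}, all blow-ups of $U$ at points $x\ne0$ are quadratic. By Lemma \ref{flat}, $U\in C^2(\R^2\setminus\{0\})$, and its approximations $U_k$ converge in $C^2_{loc}(\R^2\setminus\{0\})$.

\smallskip
\emph{Step 1.} Let $x\neq0$ and $A=D^2U(x)$. We claim that $x$ lies on a nondegenerate continuum $Z\subset\R^2\setminus\{0\}$ on which
$$g(y):=\nabla U(y)-\nabla U(x)-A(y-x)=0\qquad\text{and}\qquad D^2U=A .$$

Fix $r<|x|$, and suppose that the component of $x$ in $\{g=0\}\cap\overline B_r(x)$ is a single point. Then there are an open set $V$, with $x\in V\Subset B_r(x)$, and $\rho>0$ such that $|g|\ge4\rho$ on $\p V$. Let $k$ be large. For $B\in K_k$ set
$$g_B(y)=\nabla U_k(y)-\nabla U_k(x)-B(y-x),$$
and let $A_k=D^2U_k(x)$, so that $A_k\to A$.

Take any $B\in K_k$ with $|B-A|\le\rho/(2r)$. Then $|g_B|\ge2\rho$ on $\p V$, and $|g_B-g_{A_k}|<\rho$ in $B_r(x)$. Let $D$ be the component of $\{|g_B|<\rho\}\cap V$ containing $x$. We have $D\Subset V$ and $|g_B|=\rho$ on $\p D$. By Theorem \ref{nodal}(c),
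$$\deg(g_B,D,0)=\deg(g_{A_k},D,0)\le-2 .$$
If $D^2U_k\ne B$ everywhere in $D$, then by \eqref{det} the map $g_B:D\to B_\rho$ is a proper local diffeomorphism. It is then a diffeomorphism, which is impossible in view of its degree. Hence $D^2U_k$ takes the value $B$ in $B_r(x)$.

Now let $s=\rho/(4r)$. By strict ellipticity,
$$G(A-se_2\otimes e_2)<0<G(A+se_2\otimes e_2).$$
So there is $\sigma\in(0,s)$ such that, for all large $k$ and all symmetric $E$ with $|E|\le\sigma$, some matrix $B=A+E+te_2\otimes e_2$ with $|t|<s$ belongs to $K_k$. Since $Be_1=Ae_1+Ee_1$, the image of $B_r(x)$ under $\nabla\p_1U_k$ contains the disc of radius $\sigma$ about $Ae_1$. By the area formula $\mu_k(B_r(x))\ge\pi\sigma^2$. This contradicts $\mu_k\to\kappa\delta_0$.

Thus the component $Z$ is nondegenerate. No point $y\in Z$ is isolated in $Z$, so $(D^2U(y)-A)\tau=0$ for some unit vector $\tau$. By \eqref{det}, $D^2U(y)=A$.

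\smallskip
\emph{Step 2.} We claim that $\mathcal A=D^2U(\R^2\setminus\{0\})$ is $\mathcal H^2$-null.

For each $A\in\mathcal A$ fix a continuum $Z_A$ as in Step 1. These continua are pairwise disjoint. Each has a subcontinuum that lies in a closed vertical or horizontal strip with rational sides and joins the two sides. It suffices to consider the set $\mathcal A'$ of those $A$ that correspond to one strip, say $\{\alpha\le x_1\le\beta\}$.

For $A\in\mathcal A'$, choose points $(\alpha,s_A)$ and $(\beta,t_A)$ on this subcontinuum. Disjoint continua that cross a strip are ordered, so
$$(s_A-s_B)(t_A-t_B)>0\quad\text{for }A\ne B .$$
Hence the pairs $(s_A,t_A)$ lie on a Lipschitz graph $\Gamma$ over the diagonal. By Step 1, the triple $(s,t,A)=(s_A,t_A,A)$ satisfies
\begin{equation}\label{chord}
A\begin{pmatrix}\beta-\alpha\\ t-s\end{pmatrix}=\nabla U(\beta,t)-\nabla U(\alpha,s).
\end{equation}
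Let $T\subset\Gamma\times\R$ be the set of all $(s,t,A_{22})$ such that $A\in K$, $|A|\le M$ and \eqref{chord} holds. It is closed. By \eqref{det} it has at most one point above each point of $\Gamma$. Fubini's theorem gives $\mathcal H^2(T)=0$.

Finally, because $A$ is symmetric, \eqref{chord} expresses first $A_{12}$ and then $A_{11}$ as locally Lipschitz functions of $(s,t,A_{22})$. So $\mathcal A'$ lies in a locally Lipschitz image of $T$, and the claim follows.

\smallskip
\emph{Step 3.} Call $x\ne0$ \emph{active} if $D^2U$ is not constant in any neighborhood of $x$. By Step 2, Theorem \ref{dev} applies to $\p_1U$ in $\R^2\setminus\{0\}$. Since $A\mapsto Ae_1$ is injective on $K$, each active point lies on a \emph{ruling} along which $D^2U$ is constant. A ruling is either an open ray from the origin or a whole line missing the origin.

Consider the continuous function
$$h(x)=\nabla U(x)-D^2U(x)\,x,\qquad x\ne0 .$$
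It is constant on rulings, and $|h(x)|\le2M|x|$. So it vanishes on the rulings that are rays.

Suppose that $x$ is active and $h(x)\ne0$. Take a small disc $B$ about $x$ in which $h\neq0$. The rulings of all active points of $B$ are whole lines. Let $L$ be the ruling of $x$, and assume that it is horizontal. Let $y\in B$ with $D^2U(y)\ne D^2U(x)$.

We claim that $D^2U$ is constant on the horizontal chord of $B$ through $y$. If not, this chord contains an active point at which the Hessian equals $D^2U(y)$. The ruling of that point cannot meet $L$, so it is horizontal and contains the chord, a contradiction. It follows that $D^2U$ depends only on $x_2$ in $B$. By \eqref{oneD}, $x$ is not active.

Thus $D^2U$ and $h$ are locally constant in the open set $\{h\ne0\}$. By continuity this set is also closed in $\R^2\setminus\{0\}$. It is not the whole punctured plane, since $h(x)\to0$ as $x\to0$. Therefore $h\equiv0$, which says that $\nabla U$ is homogeneous of degree one.
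\end{proof}

\begin{proof}[Proof of Lemma \ref{cone}]
Let $g(t)=U(t,1)$ and $A(t)=D^2U(t,1)$. By homogeneity, the second order Taylor polynomial of $g$ at $t$ is
$$q_t(s)=\tfrac12A(t)(s,1)\cdot(s,1).$$
Suppose that $g''$ is not constant on some compact interval. Let $a$ and $b$ be points where it attains its minimum and its maximum on that interval, and let $J$ be the interval with endpoints $a$ and $b$.

On $J$ the functions $g-q_a$ and $q_b-g$ are convex. They vanish to first order at $a$ and at $b$ respectively. Their sum $q_b-q_a$ is therefore nonnegative on $J$. Its derivative is $\le0$ at the left endpoint of $J$ and $\ge0$ at the right endpoint. Since $q_b-q_a$ is a convex parabola, it is nonnegative on all of $\R$.

This means that $A(b)-A(a)\ge0$. Also $A(b)\neq A(a)$, because $g''(b)>g''(a)$. This contradicts \eqref{det}. So $g''$ is constant and $U$ is quadratic in $\{x_2>0\}$. The same argument applies in every half-plane.
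\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
By \eqref{blow} and Lemmas \ref{point} and \ref{cone}, every blow-up of $u$ is quadratic. By Lemma \ref{flat}, the Hessians $D^2u_k$ form a locally uniformly Cauchy sequence.
\end{proof}

\subsection{The proof of Theorem \ref{T1}}

Let $u$ and $u_k$ be given by Proposition \ref{approx}. By Proposition \ref{main}, it is enough to show that $D^2u_k$ is locally bounded in $\Omega$, uniformly in $k$.

Suppose instead that, along a subsequence,
$$x_k\to x_0\in\Omega,\qquad \Lambda_k=|D^2u_k(x_k)|\to\infty .$$
Let $P_k$ be the second order Taylor polynomial of $u_k$ at $x_k$. The $u_k$ are uniformly Lipschitz, so we may assume that $P_k/\Lambda_k\to Q(\cdot-x_0)$ for a nonzero quadratic form $Q$. Let $\gamma$ be the arclength parametrization of $\p\Omega$. Then
$$\psi_k:=\Lambda_k^{-1}(P_k-\varphi)\circ\gamma\ \longrightarrow\ \psi:=Q(\gamma-x_0)\qquad\text{in the $C^{1,1}$ norm.}$$

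Every line through $x_0$ meets $\p\Omega$ transversally, at exactly two points. If $Q$ is definite, then $\psi$ has no zeros. If $Q$ is indefinite, then $\psi$ has four simple zeros. If $Q$ has rank one, then $\psi$ has two zeros, at which $\psi''\ne0$. Near a simple zero $\psi_k$ is strictly monotone, and near a double zero it is strictly convex or strictly concave.

In all cases $\psi_k$ has at most four zeros for large $k$. In particular $u_k\not\equiv P_k$, and Theorem \ref{nodal}(a) gives at least six zeros. This is a contradiction. \qed

\subsection{The proof of Theorem \ref{T2}}

For $C^{1,1}$ functions, solving \eqref{eq} a.e.\ is the same as solving it in the viscosity sense. By Theorem \ref{T1} and uniqueness in the discs $B_r$, $r<1$, we have $u\in C^2(B_1)$. The proof also shows that $u$ is a limit in $C^2_{loc}(B_r)$ of solutions of $G_k=0$.

Suppose that there is no uniform modulus of continuity. Then there is a sequence of solutions with $|D^2u|\le M$ whose Hessians are not equicontinuous in $\overline B_{1/2}$, and we may assume the same of every subsequence. Replace the $j$-th term by a solution of $G_{k_j}=0$, $k_j\to\infty$, that is within $1/j$ of it in $C^2(\overline B_{3/4})$. After subtracting affine functions, a subsequence defines a limit solution in $B_{3/4}$. This contradicts Proposition \ref{main}.

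The last assertion follows by applying the estimate to $R^{-2}u(Rx)$ and letting $R\to\infty$. \qed

\section{The proof of Theorem \ref{T3}}

Let $u_k$ solve $G_k(D^2u_k)=0$ in $B_1$ with $u_k=u$ on $\p B_1$. By Proposition \ref{approx}, $u_k\to u$ uniformly. Twice below we use coordinates that depend on $k$, centered at points $x_k\to x_0$ and with converging axes. We keep the names $u_k$, $u$, $G_k$, $G$ for the transformed objects, which converge as before.

\begin{lem}\label{lip}
The gradients $\nabla u_k$ are locally bounded in $B_1$, uniformly in $k$.
\end{lem}

\begin{proof}
Suppose that $x_k\to x_0\in B_1$ and $M_k=|\nabla u_k(x_k)|\to\infty$. Choose coordinates in which $x_k=0$ and $\nabla u_k(0)=M_ke_2$. Fix $r\in(0,1/8)$ such that $\overline B_{5r}$ lies in the domain of $u$.

By Theorem \ref{nodal}(b), four arcs on which
\begin{equation}\label{arc}
u_k=u_k(0)+M_kx_2
\end{equation}
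join $0$ to $\p B_{4r}$, and they meet only at $0$. They lie in the strip $|x_2|\le C/M_k$. Two of them end on the same side of the $x_2$-axis, say on the right. Thus there are disjoint arcs $Z'$ and $Z''$, with $Z'$ below $Z''$, which cross the slab $T=\{r<x_1<3r\}$ and on which \eqref{arc} holds.

Let $\ell(x_1)$ be the affine function that agrees with $u(x_1,0)$ at $x_1=r$ and at $x_1=3r$. The change $u(x_1,x_2)\mapsto-u(x_1,-x_2)$ preserves the situation, so we may assume that $u(2r,0)\le\ell(2r)$. Since $G(0)=0$ and $G$ is strictly elliptic, we can fix $\delta>0$ with $G(\mathrm{diag}(-2\delta,2))>0$. We compare $u_k$ with
$$\phi(x)=\ell(x_1)+\delta\big(r^2-(x_1-2r)^2\big)+x_2^2+Nx_2,\qquad N>0,$$
in the part $D$ of $T$ that lies below $Z''$ and above the line $x_2=-\eta$.

At a point of $Z''$ with $x_1=2r$ we have
$$u_k-\phi\le-\delta r^2+o(1).$$
On the lateral sides of $D$ we have $\ell(x_1)=u(x_1,0)$ and $Nx_2\le o(1)$. Using the continuity of $u$, we fix $\eta$ small, independently of $N$, so that $u_k-\phi\ge-\delta r^2/2$ on these sides for large $k$. Next we fix $N$ so large that $u_k-\phi\ge0$ on the bottom of $D$. Finally, $G_k(D^2\phi)>0$ for large $k$, so $u_k-\phi$ has no minimum inside $D$.

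Hence the minimum over $\overline D$ is attained at a point $z_0\in Z''\cap T$. The vertical ray going down from $z_0$ meets $Z'$ at a point $z_1\in D$. By \eqref{arc} and minimality,
$$M_k|z_0-z_1|=u_k(z_0)-u_k(z_1)\le\phi(z_0)-\phi(z_1)\le(N+1)|z_0-z_1| .$$
This is false for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By Proposition \ref{main}, no subsequence of $D^2u_k$ is bounded near $x_0$. So there are points $x_k\to x_0$ with $|D^2u_k(x_k)|\to\infty$. After changing the sign of $u$ if necessary, we choose coordinates in which $x_k=0$ and
$$A_k:=D^2u_k(0)=\mathrm{diag}(m_k,\Lambda_k),\qquad |m_k|\le\Lambda_k\to\infty .$$
By Lemma \ref{lip} we may assume that $\nabla u_k(0)\to b$ and $m_k\to m\in[-\infty,\infty]$. Let $w_k$ be the difference between $u_k$ and its second order Taylor polynomial at $0$. For $t\neq0$,
$$w_k(t,0)\to\zeta(t):=u(t,0)-u(0)-b_1t-mt^2/2\in[-\infty,\infty].$$

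Suppose that there are $\alpha<0<\beta$, with $(\alpha,0)$ and $(\beta,0)$ in the domain of $u$, such that $\zeta(\alpha)\ne0$ and $\zeta(\beta)\ne0$. Consider a rectangle $R=(\alpha,\beta)\times(-h,h)$ compactly contained in the domain. If $m$ is finite, we take any small $h$. If $m$ is infinite, then $\zeta$ vanishes at no $t\neq0$, and we take $-\alpha=\beta=h/2$ small. In both cases $w_k<0$ on the top and bottom of $R$ for large $k$.

On a vertical side, Lemma \ref{lip} gives
$$|\p_2w_k+\Lambda_kx_2|\le C .$$
So $w_k$ is strictly monotone where $x_2>C/\Lambda_k$ and where $x_2<-C/\Lambda_k$. In between, $w_k$ differs by $O(1/\Lambda_k)$ from its value at $x_2=0$, and so it does not vanish. Thus $w_k$ has at most four zeros on $\p R$. This contradicts Theorem \ref{nodal}(a) with $d\ge3$.

It follows that $m$ is finite, and that $\zeta$ vanishes on one of the two segments of the $x_1$-axis joining $0$ to the boundary. This is (1), with $e=e_1$ or $e=-e_1$.

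To prove (2), let $B\in K$ and $B^k=B-G_k(B)I$. Then $B^k\in K_k$ and $B^k\to B$. By \eqref{det},
$$(m_k-B^k_{11})(\Lambda_k-B^k_{22})\le(B_{12}^k)^2,$$
and so $B_{11}\ge m$ for every $B\in K$. By strict ellipticity, $B+e_2\otimes e_2-sI\in K$ for some $s>0$. Applying the inequality to this matrix gives $B_{11}\geq m+s>m$.
\end{proof}

\section{The proof of Theorem \ref{T4}}

In this section we do not subtract a quadratic polynomial to make $G(0)=0$. For a symmetric matrix with eigenvalues $\lambda_1\ge\lambda_2$, the inequality $F\ge0$ means that
$$\lambda_1\ge t_0\quad\text{and}\quad\lambda_2\ge f(\lambda_1).$$
In particular, viscosity solutions of \eqref{hess} are convex \cite{ALL}. We denote points by $(x,y)$.

Let $\beta(s)=1/f^{-1}(s)$ for $0<s\le t_0$, and $\beta(0)=0$. This function is continuous and increasing. The functions $\tau\mapsto\sqrt{f(\tau^2)}$ and $\sigma\mapsto\sqrt{f^{-1}(\sigma^2)}$ are inverse to each other, so the areas under their graphs are finite or infinite together. Hence \eqref{osg} is equivalent to $\int_0(s\beta(s))^{-1/2}ds=\infty$. By the monotonicity of $\beta$, it is also equivalent to
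\begin{equation}\label{vaz}
\int_0\Big(\int_0^s\beta\Big)^{-1/2}ds=\infty .
\end{equation}
This is V\'azquez's condition for the strong maximum principle \cite{V}.

Both of our barriers are partial Legendre transforms
$$\phi(x,y)=\max_p\,\big(py-c(x)\eta(p)\big),$$
with $\eta$ convex and $p$ ranging over a compact interval. Suppose that $c(x)>0$ and that the maximum is attained at an interior point $p$ with $\eta''(p)>0$. Then $y=c\eta'(p)$, the function $\phi$ is $C^2$ nearby, and
\begin{equation}\label{leg}
\begin{gathered}
\phi_y=p,\qquad \phi_{yy}=\frac1{c\eta''},\qquad \det D^2\phi=-c''\eta\,\phi_{yy},\\
\Delta\phi=\big(1+(c'\eta')^2\big)\phi_{yy}-c''\eta .
\end{gathered}
\end{equation}

\subsection{Sufficiency}

Assume \eqref{vaz}, and let $u$ be a solution that is not $C^2$. Apply Theorem \ref{T3} in a small disc. Since $u$ is convex, $m\ge0$. Since $Ae\cdot e$ takes all positive values on $K$, $m\le0$. So $u$ is affine on a segment.

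We rotate, rescale quadratically, and subtract the supporting affine function with the largest slope in $y$. Then $u$ is defined in $B_3$, and
$$u\ge0,\qquad u(x,0)=0\ \text{ for }|x|\le2,\qquad u(0,y)=o(y)\ \text{ as }y\downarrow0 .$$
By convexity, $u(x,y)\le u(0,2y)/2$ for $|x|\le1$ and small $y>0$. Hence there is $y_1>0$ such that, in $R=[-1,1]\times[0,y_1]$, the slopes of $u$ in $y$ are at most $1/2$. In particular $u\le y/2$ in $R$.

Let $c=(1-x^2)^2$, and let $\eta$ solve
$$\eta''=10\beta(4\eta),\qquad\eta(0)=0,\qquad\eta'(0)=\eps>0 .$$
We have $(\eta')^2=\eps^2+20\int_0^\eta\beta(4s)\,ds$. By \eqref{vaz}, the solution exists on $[0,1]$ for small $\eps$, and $\eta(1)$ and $\eta'(1)$ tend to $0$ with $\eps$. Fix $\eps$ so that
$$\eta(1)\le\min\{y_1/2,\ t_0/8\},\qquad \eta'(1)\le1/2 .$$
Define $\phi$ with $p\in[0,1]$. Then $\phi\ge0$, $\phi(\pm1,y)=y$ and $\phi(x,y_1)\ge y_1/2$. Therefore $u\le\phi$ on $\p R$.

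Suppose that $u-\phi$ has a positive maximum at an interior point of $R$. The function $\phi$ is $C^1$ there, because the maximizing $p$ is unique. So the convex function $u$ is differentiable at that point, with $u_y=\phi_y=p$. Since $u>0$ there and $u(x,0)=0$, we get $0<p\le1/2$. Thus \eqref{leg} applies, and the eigenvalues of $D^2\phi$ satisfy $\lambda_2\ge f(\lambda_1)>0$.

This forces $c''<0$. Hence $c\ge4/9$ and $|c''|\le4$, while $|c'\eta'|\le1$. By \eqref{leg},
$$f(\lambda_1)\le\lambda_2\le\frac{\det D^2\phi}{\phi_{yy}}\le4\eta,$$
so $\lambda_1\ge f^{-1}(4\eta)$. On the other hand, using $4\eta\le t_0/2\le f^{-1}(4\eta)/2$,
$$\lambda_1\le\Delta\phi\le\frac{9}{2\eta''}+4\eta\le\Big(\frac9{20}+\frac12\Big)f^{-1}(4\eta).$$
This is a contradiction, and so $u\le\phi$ in $R$.

Since $\eta(p)\ge\eps p$, we have $\phi=0$ where $0\le y\le\eps c(x)$. Thus $u$ vanishes in an open set. This is impossible, because $F(0)<0$.

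\subsection{Necessity}

We construct a singular solution in the manner of Pogorelov \cite{P2}. Assume that \eqref{vaz} fails. Then, by quadrature, there is an even function $\eta\in C^2([-p_0,p_0])$ with
$$\eta''=\tfrac12\beta(\eta),\qquad\eta(0)=\eta'(0)=0,\qquad\eta(p)>0\ \text{ for }p\ne0 .$$
Let $c=2-x^2$, and define $\phi$ with $p\in[-p_0,p_0]$ in a small disc $B_r$. Then $\phi\ge0$ and $\phi(x,0)=0$.

For $y\ne0$ the maximizing $p$ is small and nonzero. By \eqref{leg}, $D^2\phi$ is positive definite, and
$$\lambda_1\ge\phi_{yy}\ge f^{-1}(\eta),\qquad
\lambda_2\ge\frac{\det D^2\phi}{\Delta\phi}=\frac{2\eta}{1+(c'\eta')^2+2c\eta\eta''}\ge\eta ,$$
provided that $r$ is small. Hence $\lambda_1\geq t_0$ and $\lambda_2\ge f(\lambda_1)$. On the line $y=0$ we have $\phi_y=0$, and $\phi_{yy}\to\infty$ as $y\to0$. So no $C^2$ function touches $\phi$ from above there. Thus $\phi$ is a viscosity subsolution in $B_r$.

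Let $u$ be the viscosity solution of \eqref{hess} in $B_r$ with $u=\phi$ on $\p B_r$. By comparison, $u\ge\phi\ge0$. Also $u$ is convex and vanishes at $(\pm r,0)$, so it vanishes on the horizontal diameter. A $C^2$ solution has $u_{xx}\ge\lambda_2>0$. Therefore $u$ is not $C^2$ near any point of this diameter. \qed

\end{document}
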